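\documentclass{amsart}
\usepackage{amssymb}
\usepackage[linktocpage=true]{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\CE}{{\mathcal E}}
\newcommand{\CQ}{{\mathcal Q}}
\newcommand{\UH}{{\mathcal{UH}}}
\newcommand{\e}{\varepsilon}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\wid}{wid}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{defi}{Definition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}

\begin{document}

\title[Cantor spectrum on the line]{Cantor spectrum for two-frequency
Schr\"odinger operators on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

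\begin{abstract}
Let $V$ be a real trigonometric polynomial on the two-torus that is not a
function of a single linear form. We prove that $-d^2/dt^2+V(t,x+\alpha t)$
has Cantor spectrum for all but countably many $\alpha$. There is no condition
on the size of $V$ or on the energy. In particular, the result applies to the
quasiperiodic Mathieu equation at any nonzero couplings. The proof moves the
frequency into the complex plane and uses the flat geometry of the complex WKB
method.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\T=\R/\Z$. This paper concerns the operators on $L^2(\R)$ given by
\begin{equation}\label{operator}
(H_{\alpha,\lambda,x}\psi)(t)=-\psi''(t)+\lambda V(t,x+\alpha t)\psi(t),
\end{equation}
with potential $V:\T^2\to\R$, coupling $\lambda\in\R$, phase $x\in\T$ and
frequency $\alpha\in\R$. When $\alpha$ is irrational, the spectrum
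$\Sigma_{\alpha,\lambda}$ does not depend on $x$, is unbounded above, and has
no isolated points. As usual, it is called a \emph{Cantor set} if it also has
empty interior.

Let $A(x)=A^{E,\alpha}(x)$ be the matrix that sends $(\psi(0),\psi'(0))$ to
$(\psi(1),\psi'(1))$ for every solution of $H_{\alpha,\lambda,x}\psi=E\psi$.
It has determinant one and defines the cocycle
$(x,w)\mapsto(x+\alpha,A(x)w)$. Its iterates
$$
A_n(x)=A(x+(n-1)\alpha)\cdots A(x),\qquad
A_{-n}(x)=A_n(x-n\alpha)^{-1}\qquad(n\ge0)
$$
are the transfer matrices from time $0$ to time $\pm n$. Our potentials are
entire, so $A$ is entire in $(x,E,\alpha)$. Following Avila \cite{avila}, put
$$
L_\alpha(E,y)=\lim_{n\to\infty}\frac1n\int_\T\log\|A_n(x+iy)\|\,dx,
\qquad E\in\C,\ y\in\R.
$$
This is a nonnegative convex function of $y$, and $L_\alpha(E)=L_\alpha(E,0)$
is the Lyapunov exponent.

\subsection{Main result and review of earlier work}

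Throughout, $V(\theta)=\sum_{\ell\in\Z^2}\hat V_\ell\,e^{2\pi i\ell\cdot\theta}$
satisfies two conditions:
\begin{itemize}
\item $V$ is a real trigonometric polynomial;
\item the set $\{\ell:\hat V_\ell\ne0\}$ spans $\R^2$.
\end{itemize}
The second one cannot be dropped. If it fails, the potential in
\eqref{operator} is periodic for every $\alpha$, and the spectrum consists of
bands.

\begin{thma}[Main Theorem]
Let $V$ be as above and let $\lambda\neq0$. There is a countable set
$\CE_\lambda\supset\Q$ such that $\Sigma_{\alpha,\lambda}$ is a Cantor set for
every $\alpha\in\R\setminus\CE_\lambda$.
\end{thma}

The basic example is the quasiperiodic Mathieu equation, known in physics as
the bichromatic lattice \cite{roati}.

\begin{corollary}\label{c.mathieu}
Let $\lambda_1,\lambda_2$ be nonzero real numbers. For all but countably many
$\alpha$, the operator
$$
-\frac{d^2}{dt^2}+\lambda_1\cos2\pi t+\lambda_2\cos2\pi(x+\alpha t)
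$$
has Cantor spectrum.
\end{corollary}

The operators \eqref{operator} are the setting of the classical papers of
Dinaburg--Sinai \cite{DS}, Johnson--Moser \cite{JM} and Moser--P\"oschel
\cite{MP}. For Diophantine frequencies, Eliasson \cite{eliasson} obtained
Cantor spectrum for generic analytic potentials in the perturbative regime of
small coupling or high energy. See also \cite{BPS}, and \cite{FJP} for generic
results in low regularity. Fr\"ohlich--Spencer--Wittwer \cite{FSW} and
Sorets--Spencer \cite{SS} studied the Mathieu case at large coupling and low
energy, where the exponent is positive. Fedotov--Klopp \cite{FK} studied the
adiabatic limit. We know of no earlier result that gives Cantor spectrum for a
prescribed trigonometric polynomial on the line, even at small coupling.

Much more is known for one-frequency operators on $\ell^2(\Z)$.
Avila--Jitomirskaya \cite{AJ} solved the Ten Martini Problem for the cosine,
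and Ge--Jitomirskaya--You \cite{GJY1} extended it to an open class of analytic
potentials. Sinai \cite{sinai} and Wang--Zhang \cite{WZ} treated $C^2$
cosine-like potentials at large coupling. For analytic potentials, intervals of
spectrum with positive exponent were excluded for almost every frequency in
\cite{GS2}, for Diophantine frequencies in \cite{HSY}, and for all irrational
frequencies in \cite{GJY2}. Wang--Xu \cite{WX} developed the method of
\cite{WZ} into a theorem on general monotone families of cocycles, which we use
below. Cantor spectrum for typical potentials is proved in \cite{LYZ,WX}.

For a \emph{given} potential, what remains is to exclude intervals on which the
exponent vanishes. On the line this cannot be avoided by taking $\lambda$
large: for Diophantine $\alpha$, the exponent vanishes on the whole high-energy
part of the spectrum \cite{eliasson}. Moreover, such intervals can occur.
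Nonperiodic two-gap potentials \cite{DMN} have the form \eqref{operator} with
$V$ real analytic, and their spectrum contains a half-line. Analytic examples
on the lattice have been announced by Argentieri and Avila; see \cite{GJY2}.
Excluding these intervals is the content of this paper.

\subsection{Idea of the proof}\label{ss.idea}

A cocycle is \emph{uniformly hyperbolic} ($\UH$) if the norms of its iterates
grow exponentially, uniformly in $x$. By Johnson's theorem \cite{johnson}, for
irrational $\alpha$ a real energy lies outside $\Sigma_{\alpha,\lambda}$ exactly
when $(\alpha,A^{E,\alpha})\in\UH$. We need the following special case of
\cite[Theorem 2.1]{WX}.

\begin{theorem}[Wang--Xu]\label{t.WX}
Let $\alpha$ be irrational and let $I$ be an open interval. Let
$B:\T\times I\to\mathrm{SL}(2,\R)$ be real analytic and homotopic to the
identity, with $\det(Bw,(\partial_EB)w)<0$ for all nonzero $w\in\R^2$. If the
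Lyapunov exponent of $(\alpha,B(\cdot,E_0))$ is positive, then $E_0$ lies in the
closure of $\{E:(\alpha,B(\cdot,E))\in\UH\}$.
\end{theorem}

Our matrix $A$ is homotopic to the identity through the transfer matrices from
time $0$ to time $t\in[0,1]$. If $\psi$ is the solution with initial data $w$,
then $\det(Aw,(\partial_EA)w)=-\int_0^1\psi^2<0$. So for irrational $\alpha$ and
every open interval $I$,
\begin{equation}\label{interior}
I\subset\Sigma_{\alpha,\lambda}\quad\Longrightarrow\quad
L_\alpha=0\ \text{ on } I.
\end{equation}
Theorem A is thereby reduced to two statements with incompatible conclusions.
Neither of them depends on Theorem \ref{t.WX}.

\begin{thmb}
Let $\alpha$ and $\alpha_n\neq\alpha$ be irrational, with $\alpha_n\to\alpha$.
Suppose that $L_\alpha$ and all the $L_{\alpha_n}$ vanish on a common open
interval $I$. Then
$$
L_\alpha(E,y)=L_\alpha(E,0)\qquad\text{for all }E\in\C\setminus\R,\ y\in\R .
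$$
\end{thmb}

\begin{thmc}
Let $\alpha$ be irrational and $\lambda\ne0$. Then
$L_\alpha(E,y)>L_\alpha(E,0)$ for some $E\in\C\setminus\R$ and $y\in\R$.
\end{thmc}

For Theorem B we study the invariant projection $P(x,E,\alpha)$ defined by the
Weyl solutions. For nonreal $E$ it is smooth in $\alpha$, and its Taylor
coefficients grow like $j!$. By Kotani theory, $P$ continues across $I$ for each
$\alpha_n$. The Taylor coefficients then continue as well, with bounds of the
same type. Truncating the series at order $N$ gives a matrix function that is
invariant up to an error $e^{-N}$, for all \emph{complex} frequencies within
$c/N$ of $\alpha$.

At a complex frequency the orbits leave the real circle. They carry this
function to the edge of the strip where $P$ is analytic, and a little beyond.
This costs almost nothing, because the exponent vanishes in the strip. Averaging
over a circle of frequencies then improves the decay of the Fourier
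coefficients of $P$. Hence $P$ is entire in $x$.

On the lattice, the analogue of Theorem C is immediate, because the highest
harmonic dominates for large $y$. On the line a single dominant harmonic can be
made small by a complex shift of $t$, so it produces no growth. We must
therefore work where a whole edge of the Newton polygon of $V$ dominates, and
there the equation has infinitely many turning points. We show that the growth
of transfer matrices is measured along shortest paths of the flat WKB metric.
Shifting the phase rotates this flat structure, and an average over rotations
gives the lower bound.

Several ingredients are borrowed. Kotani theory was combined with
Hartogs-type extension in \cite{AJ}. The first point at which $L_\alpha(E,y)$
starts to grow is central to \cite{avila,GJY1}. The description of WKB growth
rates as distances is familiar from \cite{KNPS}. The choice of a good horizontal
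circle in the complex phase goes back to \cite{SS}, and the last step of Theorem
C is a form of the avalanche principle \cite{GS1}.

\subsection{Generalization and comments}

One may also fix the frequency and vary the coupling, as in \cite{WZ}.

\begin{corollary}\label{c.coupling}
There is a countable set $\CE$, depending only on $V$, with the following
property. For each $\alpha\notin\CE$, the set $\Sigma_{\alpha,\lambda}$ is a
Cantor set for all but countably many $\lambda$.
\end{corollary}

Our argument does not identify the exceptional frequencies in Theorem A, and we
do not know whether any irrational frequency is exceptional. For every
irrational frequency we prove the following weaker statement.

\begin{prop}\label{p.halfline}
If $\alpha$ is irrational and $\lambda\ne0$, then $\Sigma_{\alpha,\lambda}$ has
gaps at arbitrarily high energies.
\end{prop}

\subsection{Structure of the paper}

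Section \ref{s.prelim} introduces the projection $P$ and estimates its
derivatives. Theorems B and C are proved in Sections \ref{s.B} and \ref{s.C},
which are independent of each other. Theorem A is deduced in Section \ref{s.A}.
The appendix proves Corollary \ref{c.coupling} and Proposition
\ref{p.halfline}.

\section{Preliminaries}\label{s.prelim}

The letters $C$ and $c$ denote positive constants that may change from line to
line. For an open interval $I$, let $\Omega_I=(\C\setminus\R)\cup I$.

Consider $-\psi''+q\psi=E\psi$ with $q$ real and bounded and $E\notin\R$. Let
$\psi_\pm$ be nonzero solutions that are square integrable at $\pm\infty$, and
write $\Psi=(\psi,\psi')$. Since $(\Im\bar\psi\psi')'=-(\Im E)|\psi|^2$, we have
\begin{equation}\label{current}
\Im(\bar\psi_+\psi_+')(t)=\Im E\int_t^\infty|\psi_+|^2,\qquad
\Im(\bar\psi_-\psi_-')(t)=-\Im E\int_{-\infty}^t|\psi_-|^2 .
\end{equation}
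Let $\Pi_\pm(t)$ be the projection of $\C^2$ onto $\C\Psi_\pm(t)$ along
$\C\Psi_\mp(t)$. Set
$$
P=\Pi_+(0)\ \text{ if }\Im E>0,\qquad P=\Pi_-(0)\ \text{ if }\Im E<0 .
$$
By \eqref{current}, the range of $P$ is spanned by a vector $(1,M(E))$ with
$\Im M(E)>0$. Its kernel is spanned by $(1,\overline{M(\bar E)})$.

For $q(t)=\lambda V(t,x+\alpha t)$ with real parameters, we write
$P(x,E,\alpha)$ and omit the variables that are fixed. For every real $\alpha$,
\begin{equation}\label{invariance}
P(x+\alpha)=A(x)P(x)A(x)^{-1}.
\end{equation}

\begin{lemma}\label{l.kotani}
Suppose that $\alpha$ is irrational and $L_\alpha=0$ on $I$. Then $P(x,E)$
extends to a continuous function on $\T\times\Omega_I$ that is holomorphic in
$E$ and satisfies \eqref{invariance}.
\end{lemma}

\begin{proof}
Kotani's theorem \cite{kotani} says that, when the exponent vanishes on an
interval, almost every operator is reflectionless there and its Weyl functions
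continue analytically through it. In our notation, $M(x,\cdot)$ is holomorphic
on $\Omega_I$ for almost every $x$. Its imaginary part is positive on
$\Omega_I$ by the minimum principle, so these functions form a normal family.
Off the real axis, $M$ is continuous in $x$. Hence the extension exists for
every $x$, is jointly continuous, and has positive imaginary part. The
assertions about $P$ follow.
\end{proof}

\begin{lemma}\label{l.flat}
In the situation of Lemma \ref{l.kotani}, let $E\in\Omega_I$. If $P(\cdot,E)$
extends holomorphically to $|\Im x|<h$, then $L_\alpha(E,y)=L_\alpha(E,0)$ for
$|y|\le h$.
\end{lemma}

\begin{proof}
The extension is a rank-one projection satisfying \eqref{invariance}. Its range
is a holomorphic line bundle over an annulus, so it has a nowhere vanishing
holomorphic section $w$. Write $A(x)w(x)=a(x)w(x+\alpha)$. Then $a$ is
holomorphic and has no zeros. Since $\det A=1$,
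$$
L_\alpha(E,y)=\Bigl|\int_\T\log|a(x+iy)|\,dx\Bigr|,\qquad |y|<h .
$$
By continuity in $y$, it suffices to show that $a$ has winding number zero
on $\T$.

For real $x$ we have $w(x)=w_1(x)(1,M(x,E))$. Let $\psi_x$ be the solution with
initial data $(1,M(x,E))$. Then $a(x)=\psi_x(1)\,w_1(x)/w_1(x+\alpha)$. We have
$\Im(\bar\psi_x\psi_x')>0$ at all real times. For nonreal $E$ this is
\eqref{current}, and for real $E$ the quantity is constant. So $\psi_x(t)$ never
vanishes, and $x\mapsto\psi_x(1)$ is homotopic to the constant $\psi_x(0)=1$ in
$\C\setminus\{0\}$.
\end{proof}

The next estimate makes no assumption on the exponent or on $\alpha$.

\begin{lemma}\label{l.derivatives}
Let $E$ and $\lambda$ range over bounded sets, with $0<\delta:=|\Im E|\le1$.
Then $P$ is a $C^\infty$ function of the real variables $(x,\lambda,\alpha)$,
and for all $a,b,j\ge0$,
$$
\|\partial_x^a\partial_\lambda^b\partial_\alpha^jP\|
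\le(C\delta^{-5})^{a+b+j+1}\,a!\,b!\,(j!)^2 .
$$
\end{lemma}

\begin{proof}
First let $q$ be any real potential with $\|q\|_\infty\le C$. Every solution
satisfies $|\psi''|\le C|\psi|$, and therefore
$\|\Psi(t)\|^2\le C\int_t^{t+1}|\psi|^2$. Put $F(t)=\int_t^\infty|\psi_+|^2$. By
\eqref{current},
$$
\delta F(t)=|\Im(\bar\psi_+\psi_+')(t)|\le\|\Psi_+(t)\|^2
\le C\bigl(F(t)-F(t+1)\bigr).
$$
It follows that
$$
\|\Psi_+(t)\|^2\le C\delta^{-1}e^{-c\delta(t-s)}\|\Psi_+(s)\|^2\quad(t\ge s),
\qquad |\Im(\bar\psi_+\psi_+')|\ge c\delta\|\Psi_+\|^2 .
$$
The same holds for $\psi_-$ with time reversed. The form $\Im(\bar\psi\psi')$
has opposite signs on $\Psi_+$ and $\Psi_-$, so the angle between the lines they
span is at least $c\delta$.

Let $X(t,s)$ be the transfer matrix from $s$ to $t$. The Green matrix
$G_q(t,s)$ of the first-order system equals $X(t,s)\Pi_+(s)$ for $t\ge s$, and
$-X(t,s)\Pi_-(s)$ for $t<s$. We have shown that
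$$
\|G_q(t,s)\|\le Ke^{-2\gamma|t-s|},\qquad K=C\delta^{-2},\quad\gamma=c\delta .
$$
With $S=\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)$, the
resolvent identity reads
\begin{equation}\label{resolvent}
G_{\tilde q}(t,s)-G_q(t,s)
=\int_\R G_q(t,r)\,(\tilde q-q)(r)\,S\,G_{\tilde q}(r,s)\,dr .
\end{equation}
In the norm $\sup e^{\gamma|t-s|}\|\cdot\|$, the integral operator on the right
has norm at most $2K\gamma^{-1}\|\tilde q-q\|_\infty$. So the Neumann series
defines the Green matrix for all \emph{complex} $\tilde q$ with
$\|\tilde q-q\|_\infty\le c\delta^3$. It is holomorphic in $\tilde q$ and
bounded by $2Ke^{-\gamma|t-s|}$.

For $n\ge0$, let $P^{(n)}$ be the projection for the potential
$\lambda V(t,x+\alpha t)\mathbf 1_{[-n,n]}(t)$. It equals $G(0,0)$ or
$\mathrm{Id}-G(0,0)$, according to the sign of $\Im E$. By \eqref{resolvent},
$$
P=P^{(0)}+\sum_{n\ge0}\bigl(P^{(n+1)}-P^{(n)}\bigr).
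$$
About any real point $(x,\lambda,\alpha)$, the $n$th term is holomorphic in the
polydisc with radii $c\delta^3$, $c\delta^3$ and $c\delta^3/(n+1)$. The two
potentials in this term differ only for $n\le|t|\le n+1$. So by
\eqref{resolvent} the term is at most $CK^2e^{-2\gamma n}$ on the polydisc. The
lemma now follows from Cauchy's estimates and
$\sum_n(n+1)^je^{-2\gamma n}\le C^{j+1}j!\,\gamma^{-j-1}$.
\end{proof}

Finally, we recall a classical way to remove a power of $\Im E$ from a bound.

\begin{lemma}\label{l.max}
Let $f$ be holomorphic on $\Omega_I$, and let
$[E_0-2\rho,E_0+2\rho]\subset I$. If $\|f(E)\|\le K|\Im E|^{-m}$ on the circle
$|E-E_0|=2\rho$, where $m\ge0$ is an integer, then $\|f(E)\|\le K(2/\rho)^m$ for
$|E-E_0|\le\rho$.
\end{lemma}

\begin{proof}
The polynomial $p(E)=(E-E_0)^2-4\rho^2$ has modulus $4\rho|\Im E|$ on the
circle, and modulus at least $3\rho^2$ on the smaller disc. Apply the maximum
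principle to $p^mf$.
\end{proof}

\section{Proof of Theorem B}\label{s.B}

Assume the hypotheses of Theorem B. For nonreal $E$, set
$$
P_j(x,E)=\frac1{j!}\,\partial_\alpha^jP(x,E,\alpha).
$$

\begin{lemma}\label{l.jets}
Each $P_j(x,\cdot)$ extends holomorphically to $\Omega_I$. For each $E_0\in I$
there are $C_0,y_0>0$ such that all the functions $P_j(\cdot,E_0)$ extend
holomorphically to $|\Im x|\le3y_0$, where they satisfy
\begin{equation}\label{gevrey}
\|P_j(x,E_0)\|\le C_0^{j+1}j! .
\end{equation}
Moreover, as formal power series in $\eta$,
\begin{equation}\label{formal}
\sum_jP_j(x+\alpha+\eta,E_0)\eta^j
=A^{E_0,\alpha+\eta}(x)\Bigl(\sum_jP_j(x,E_0)\eta^j\Bigr)
A^{E_0,\alpha+\eta}(x)^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{l.kotani}, $P_0$ extends. Suppose that $P_0,\dots,P_{j-1}$ extend,
and put $\eta_n=\alpha_n-\alpha$. By Lemma \ref{l.kotani} for $\alpha_n$, the
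functions
$$
E\mapsto\eta_n^{-j}\Bigl(P(x,E,\alpha_n)-\sum_{i<j}P_i(x,E)\eta_n^i\Bigr)
$$
are holomorphic on $\Omega_I$. By Taylor's formula and Lemma
\ref{l.derivatives}, they are bounded near the real axis by a fixed power of
$|\Im E|^{-1}$, uniformly in $n$. By Lemma \ref{l.max} they are uniformly
bounded near each point of $I$. Off the real axis they converge to $P_j$. By
Vitali's theorem they also converge near $I$, so $P_j$ extends.

Apply the same argument to difference quotients in $x$. By induction on $a$,
each $\partial_x^aP_j$ extends to $\Omega_I$, and its extension is the $a$th
derivative of the extension of $P_j$. Lemmas \ref{l.derivatives} and
\ref{l.max} now give
$$
\|\partial_x^aP_j(x,E_0)\|\le C^{a+j+1}a!\,j!,\qquad x\in\T .
$$
This yields the extension in $x$ and the bound \eqref{gevrey}.

For nonreal $E$ and real $x$, the identity \eqref{formal} is the Taylor
expansion of \eqref{invariance} in the frequency. Each of its coefficients
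involves only finitely many of the functions $\partial_x^aP_j$. So it continues
analytically, first to $E=E_0$ and then to complex $x$.
\end{proof}

\begin{prop}\label{p.entire}
For every $E_0\in I$, the function $P_0(\cdot,E_0)$ is entire.
\end{prop}

\begin{proof}
We omit $E_0$ from the notation. Let $|\Im x|<h$ be the largest strip to which
$P_0$ extends, and suppose that $h<\infty$. By Lemma \ref{l.jets} we have $h>0$,
and by Lemma \ref{l.flat} we have $L_\alpha(E_0,y)=0$ for $|y|\le h$. Therefore
$$
\Lambda(s):=\max_\pm L_\alpha\bigl(E_0,\pm(h+s)\bigr),\qquad0\le s\le1,
$$
is continuous, with $\Lambda(0)=0$. Below, $\beta=\alpha+\eta$ is a complex
frequency, $\sigma=|\Im\eta|>0$, and $A^\beta_n$ denotes the iterates of
$A^{E_0,\beta}$ over $x\mapsto x+\beta$.

\medskip
\noindent\emph{Step 1: growth along complex orbits.}
Fix $s\in[0,1]$ and $\e>0$. We claim that if $|\eta|$ is small enough and the
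points $x,x+\beta,\dots,x+n\beta$ all lie in $|\Im z|\le h+s$, then
\begin{equation}\label{growth}
\log\|A_n^\beta(x)\|\le\e n+\frac{2s\Lambda(s)}{\sigma}+C_{\e,s}.
\end{equation}

By unique ergodicity \cite{furman}, on each horizontal circle the exponent is a
uniform upper bound for the growth rate. Using also the maximum principle, we
can choose $m$ such that
$$
\|A_m^\alpha\|\le e^{m\e/2}\ \text{ on }|\Im z|\le h,\qquad
\|A_m^\alpha\|\le e^{m(\Lambda(s)+\e/2)}\ \text{ on }|\Im z|\le h+s .
$$
For small $|\eta|$, the same bounds hold for $A_m^\beta$ with $\e$ in place of
$\e/2$. Cut the product into blocks of length $m$ and a bounded remainder. At
most $2s/(m\sigma)+2$ blocks start outside $|\Im z|\le h$. This proves
\eqref{growth}. Since $\|B^{-1}\|=\|B\|$ in $\mathrm{SL}(2,\C)$, the bound also
holds for backward orbits.

\medskip
\noindent\emph{Step 2: an almost invariant function.}
Let $k$ be a large positive integer, and put
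$$
N=\lceil2\pi(h+1)k\rceil,\qquad r=\frac1{2eC_0N},\qquad
Z(x)=Z(x,\eta)=\sum_{j<N}P_j(x)\eta^j .
$$
As $k\to\infty$, the product $kr$ tends to a constant $b>0$. By \eqref{gevrey},
$\|Z\|\le2C_0$ for $|\Im x|\le3y_0$ and $|\eta|\le er$. Hence
$Z(x+\beta)-A^\beta(x)Z(x)A^\beta(x)^{-1}$ is holomorphic and bounded by a
constant for $|\Im x|\le2y_0$ and $|\eta|\le er$. By \eqref{formal}, it vanishes
to order $N$ at $\eta=0$. The Schwarz lemma gives
\begin{equation}\label{almost}
\|Z(x+\beta)-A^\beta(x)Z(x)A^\beta(x)^{-1}\|\le Ce^{-N},
\qquad|\Im x|\le2y_0,\ |\eta|\le r .
\end{equation}

\medskip
\noindent\emph{Step 3: Fourier coefficients at a complex frequency.}
Let
$$
f_k(\eta)=\int_\T Z(x,\eta)e^{2\pi ikx}\,dx .
$$
This is a polynomial in $\eta$, bounded by $2C_0$ for $|\eta|\le r$. We claim
that for every $s\in[0,1]$ and every $\phi$ with $\sin\phi\ne0$,
\begin{equation}\label{fourier}
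\limsup_{k\to\infty}\frac1k\log\|f_k(re^{i\phi})\|
\le-2\pi(h+s)+\frac{4s\Lambda(s)}{b|\sin\phi|}.
\end{equation}

Take $\eta=re^{i\phi}$, and let $\pm$ be the sign of $\sin\phi$. Then
$x\mapsto x\pm\beta$ raises the imaginary part by $\sigma=r|\sin\phi|$. For
$n\ge0$, define a periodic holomorphic function $Z_n$ on the strip
$|\Im z-n\sigma|\le y_0$ by
$$
Z_n(x\pm n\beta)=A^\beta_{\pm n}(x)\,Z(x)\,A^\beta_{\pm n}(x)^{-1}.
$$
Let $J_n=\int Z_n(z)e^{2\pi ikz}\,dz$, taken over any horizontal circle in this
strip. Thus $J_0=f_k(\eta)$. Put
$$
n_*=\Bigl\lfloor\frac{h+s}{\sigma}\Bigr\rfloor,\qquad
\Gamma=\max_{0\le n\le n_*}\ \max_{x\in\T}\|A^\beta_{\pm n}(x)\| .
$$
For real $x$, the cocycle identity gives
$$
(Z_{n+1}-Z_n)(x\pm n\beta)
=A^\beta_{\pm n}(x)\,(Z_1-Z_0)(x)\,A^\beta_{\pm n}(x)^{-1},
$$
and $\|(Z_1-Z_0)(x)\|\le Ce^{-N}$ by \eqref{almost}. Computing both $J_n$ and
$J_{n+1}$ on the circle $\Im z=n\sigma$, we get
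$\|J_{n+1}-J_n\|\le C\Gamma^2e^{-N}$ for $n<n_*$. Also
$\|J_{n_*}\|\le C\Gamma^2e^{-2\pi kn_*\sigma}$. Since $k\sigma$ is bounded and
$N\ge2\pi k(h+s)$, it follows that
$$
\|f_k(\eta)\|\le C(1+n_*)\,\Gamma^2e^{-2\pi k(h+s)} .
$$
For fixed $\phi$ we have $n_*=O(k)$ and $k\sigma\to b|\sin\phi|$. Estimate
$\Gamma$ by \eqref{growth}, let $k\to\infty$, and then let $\e\to0$. This proves
\eqref{fourier}.

\medskip
\noindent\emph{Step 4: averaging over the frequency.}
Fix $s_0\in(0,1]$ with $8\Lambda(s_0)\le\pi b$. The inequality
$|\sin\phi|\ge1/2$ holds on two thirds of the circle. There we use
\eqref{fourier} with $s=s_0$ and get the bound $-2\pi h-\pi s_0$. Almost
everywhere on the rest of the circle we use $s=0$ and get $-2\pi h$.

The functions $\frac1k\log\|f_k\|$ are subharmonic and uniformly bounded above
on $|\eta|\le r$. The submean inequality and Fatou's lemma yield
$$
\limsup_{k\to\infty}\frac1k\log\Bigl\|\int_\T P_0(x)e^{2\pi ikx}\,dx\Bigr\|
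\le-2\pi\Bigl(h+\frac{s_0}3\Bigr).
$$
The same bound holds with $e^{-2\pi ikx}$, by following the orbits downwards in
Step 3. So $P_0$ extends to $|\Im x|<h+s_0/3$, contrary to the choice of $h$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem B}]
For $k\neq0$, let
$$
u_k(E)=\frac1{|k|}\log\Bigl\|\int_\T P_0(x,E)e^{2\pi ikx}\,dx\Bigr\| .
$$
These functions are subharmonic on $\Omega_I$, or identically $-\infty$, and
they are locally uniformly bounded above. By Proposition \ref{p.entire}, they
tend to $-\infty$ at each point of $I$ as $|k|\to\infty$.

Given a nonreal $E$, choose a polygonal domain that contains $E$, has closure in
$\Omega_I$, and has one side in $I$. Then $u_k(E)$ is at most the integral of
$u_k$ against harmonic measure, and the side in $I$ has positive measure. By
Fatou's lemma, $u_k(E)\to-\infty$. Thus $P_0(\cdot,E)$ is entire, and Lemma
\ref{l.flat} completes the proof.
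\end{proof}

\section{Proof of Theorem C}\label{s.C}

\subsection{The semiclassical limit}

Let $\omega=(1,\alpha)$, and let $\Delta$ be the convex hull of
$\{\ell:\hat V_\ell\neq0\}$. By our assumptions on $V$, it is a symmetric
polygon with the origin in its interior. The line $\ell\cdot\omega=0$ contains
no nonzero lattice point, so it crosses some edge $\mathsf e$ of $\Delta$ at an
interior point of that edge. Choose $\nu\in\R^2$ with $\ell\cdot\nu=1$ on
$\mathsf e$ and $\ell\cdot\nu<1$ on $\Delta\setminus\mathsf e$. Put
$$
W(\theta)=\lambda\sum_{\ell\in\mathsf e}\hat V_\ell\,e^{2\pi i\ell\cdot\theta},
\qquad Q_{\theta,\zeta}(t)=W(\theta+t\omega)-\zeta .
$$
For $\tau>0$, let $\hbar=e^{-\pi\tau}$. The eigenvalue equation with potential
$\lambda V(\theta-i\tau\nu+t\omega)$ and energy $E=\zeta\hbar^{-2}$ has the form
\begin{equation}\label{semiclassical}
\hbar^2\psi''=Q^\hbar(t)\psi,
\end{equation}
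where $Q^\hbar\to Q_{\theta,\zeta}$ as $\hbar\to0$, locally uniformly in
$(t,\theta,\zeta)\in\C^4$. In this section $\Psi=(\psi,\hbar\psi')$, and
transfer matrices act on this vector.

Let $\CQ$ be the family of all $Q_{\theta,\zeta}$ with $|\Im\theta|\le1$ and
$|\zeta|\le1$. It is a compact family of nonconstant entire functions, invariant
under real translations of $t$. It has two further properties.
\begin{itemize}
\item $|Q(t)|\to\infty$ as $|\Im t|\to\infty$, uniformly on $\CQ$. Indeed, the
two endpoints of $\mathsf e$ carry nonzero coefficients, and $\ell\cdot\omega$
has opposite signs at them.
\item $\CQ$ is invariant under rotations. For real $\phi$,
\begin{equation}\label{rotation}
e^{2\pi i\phi}Q_{\theta,\zeta}=Q_{\theta+\phi\nu,\ e^{2\pi i\phi}\zeta}.
\end{equation}
\end{itemize}

For $Q\in\CQ$ and a path $\gamma$ in $\C$, define its length and its width by
$$
\len_Q\gamma=\int_\gamma|\sqrt Q\,dt|,\qquad
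\wid_Q\gamma=\int_\gamma|\Re(\sqrt Q\,dt)| .
$$
Let $D_Q(a,b)$ be the infimum of the widths of the paths from $a$ to $b$, and
write $D_T(Q)=D_Q(0,T)$. Below, $T$ and $T'$ are positive integers.

\begin{lemma}\label{l.geodesic}
There are $c_0,C>0$ with the following property. For all $Q\in\CQ$ and all $T$,
there is a shortest path $\gamma$ from $0$ to $T$. It satisfies
$\len_Q\gamma\ge c_0T$ and lies in the strip $|\Im t|\le C$.
\end{lemma}

\begin{proof}
A path from $t_0$ to the circle $|t-t_0|=1$ has length at least
$$
\int_0^1\min_{|t-t_0|=\rho}|Q(t)|^{1/2}\,d\rho .
$$
This is a positive continuous function of $(Q,t_0)$, and it is large when
$|\Im t_0|$ is large. By compactness and translation invariance, it is at least
some $c_0>0$. So the metric is complete, shortest paths exist, and the lower
bound holds.

Let $K$ be the supremum of $|Q|^{1/2}$ over $\CQ$ and the real axis. Choose
$H$ such that $|Q|^{1/2}\ge K+1$ for $|\Im t|\ge H$. Consider an excursion of
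$\gamma$ into $|\Im t|>H$, of Euclidean length $l$. Its length in the metric is
at least $(K+1)l$. Its endpoints can be joined by way of the real axis with
length at most $Kl+C$. Hence $l\le C$.
\end{proof}

We use the standard description of shortest paths for a quadratic differential
\cite{strebel}. Such a path consists of finitely many \emph{straight segments},
along each of which $\int\sqrt Q\,dt$ moves on a line. Consecutive segments meet
at a zero of $Q$. Both angles between them, measured in the metric, are at
least $\pi$.

\begin{defi}
We call $Q\in\CQ$ \emph{generic} if its zeros are simple and every
nondegenerate straight segment with endpoints in $Q^{-1}(0)\cup\Z$ has positive
width.
\end{defi}

For fixed $\theta$, the zeros of $Q_{\theta,\zeta}$ are simple for all but
countably many $\zeta$. For fixed $Q$, the integrals of $\sqrt Q\,dt$ over the
segments in the definition take only countably many values. So if $Q$ has simple
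zeros, then $e^{2\pi i\phi}Q$ is generic for all but countably many $\phi$. The
flow \eqref{rotation} preserves Lebesgue measure in $(\Re\theta,\zeta)$. By
Fubini's theorem, for each value of $\Im\theta$,
\begin{equation}\label{ae}
Q_{\theta,\zeta}\text{ is generic for almost every }(\Re\theta,\zeta).
\end{equation}

\begin{lemma}\label{l.wkb}
Let $Q$ be generic, and let $\gamma$ be a shortest path from $0$ to $T$. Let
$Q^\hbar\to Q$ locally uniformly, and let $B_\hbar$ be the transfer matrix of
\eqref{semiclassical} from $0$ to $T$. Then
$$
\lim_{\hbar\to0}\hbar\log\|B_\hbar\|=\wid_Q\gamma=D_T(Q).
$$
\end{lemma}

\begin{proof}
Take solutions with $\|\Psi_\hbar(0)\|=1$. By the differential equation, the
functions $\hbar\log\|\Psi_\hbar\|$ are locally Lipschitz on $\C$, uniformly in
$\hbar$. Let $u$ be a locally uniform limit of them along a sequence
$\hbar\to0$. We first describe $u$.

Near a point where $Q\ne0$, let $\xi=\int\sqrt Q\,dt$. The Liouville--Green
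approximation \cite[Chapter 6]{olver} gives, in a small neighbourhood, two
solutions of the form
$$
\exp\Bigl(\pm\frac1\hbar\int\sqrt{Q^\hbar}\,dt\Bigr)\,
Q^{-1/4}\bigl((1,\pm\sqrt Q)+o(1)\bigr).
$$
Their directions stay apart. Expanding $\Psi_\hbar$ in this basis, we find that
locally
\begin{equation}\label{localform}
u=\max(a_++\Re\xi,\ a_--\Re\xi)
\end{equation}
for some constants $a_\pm\in[-\infty,\infty)$. In particular,
$|u(T)-u(0)|\le D_T(Q)$.

Now let $t_0$ be a zero of $Q$, and let $\xi=\int_{t_0}^t\sqrt Q\,dt$. The zero
is simple, so the curves $\Re\xi=0$ divide a small neighbourhood of $t_0$ into
three sectors. A suitable branch of $\xi$ maps each sector onto a half-disc in
$\Re\xi>0$. By \eqref{localform}, on each half-disc $u$ is a convex function of
$\Re\xi$ with slopes $\pm1$. After shrinking the neighbourhood, we thus have
$u=u(t_0)\pm\Re\xi$ on each sector. The minus sign occurs in at most one sector.
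Indeed, any two sectors are adjacent, and two minus signs would give
$u=u(t_0)-|\Re\xi|$ near their common boundary, contrary to \eqref{localform}.

Since $Q$ is generic, $\Re\xi$ is strictly monotone on each segment of $\gamma$.
So $u$ is piecewise affine along $\gamma$, with nonzero slopes and total
variation $\wid_Q\gamma$. We claim that it has no interior local maximum. Away
from the zeros of $Q$, this follows from \eqref{localform}. At a zero, the two
segments of $\gamma$ lie in different open sectors, because each sector has
angle $\pi$. So $u$ increases away from the zero along at least one of them.
This proves the claim, and consequently
\begin{equation}\label{valley}
\max_\gamma u=\max\bigl(u(0),u(T)\bigr),\qquad
u(0)+u(T)-2\min_\gamma u=\wid_Q\gamma .
\end{equation}

Let $F$ be any limit point of $\hbar\log\|B_\hbar\|$. As initial data take the
two orthonormal singular vectors of $B_\hbar$. Along a subsequence we get limits
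$u^\pm$ with $u^\pm(0)=0$ and $u^\pm(T)=\pm F$. The determinant of the two
solutions has modulus one, so $u^++u^-\ge0$. By \eqref{valley}, $u^+\le F$ on
$\gamma$, and hence $\min_\gamma u^-=-F$. The second identity in \eqref{valley},
applied to $u^-$, gives $F=\wid_Q\gamma$. Finally,
$F=|u^-(T)-u^-(0)|\le D_T(Q)\le\wid_Q\gamma$.
\end{proof}

\begin{lemma}\label{l.width}
The functions $D_T$ have the following properties.
\begin{enumerate}
\item Each $D_T$ is continuous on $\CQ$.
\item There is $C_1$ such that
$D_Q(0,T+T')\ge D_Q(0,T)+D_Q(T,T+T')-C_1$ for all $Q\in\CQ$ and all $T,T'$.
\item There are $c_1>0$ and arbitrarily large $T$ such that
$D_T(Q_{\theta,0})\ge2c_1T$ for all $\theta\in\T^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) As an infimum of continuous functions, $D_T$ is upper semicontinuous. Let
$Q_n\to Q$ with $Q_n$ generic, and let $\gamma_n$ be a shortest path for $Q_n$.
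These paths have bounded lengths, so they lie in a fixed closed disc.

Surround the finitely many zeros of $Q$ in that disc by discs of radius $\e$.
For each small disc in turn, replace the part of the path between its first and
last visits by a chord. The chords have total width at most $C\e$. The rest of
the new path is a part of $\gamma_n$ on which $|Q_n|\ge c_\e$, so its Euclidean
length is bounded as $n\to\infty$. By Lemma \ref{l.wkb},
$$
D_T(Q)\le\wid_{Q_n}\gamma_n+C\e+o(1)=D_T(Q_n)+C\e+o(1).
$$
Thus $D_T(Q_n)\to D_T(Q)$ for every generic sequence $Q_n\to Q$. Generic
functions are dense in $\CQ$ by \eqref{ae}, so $D_T$ is continuous.

(2) By (1) we may assume that $Q$ is generic. By Lemma \ref{l.geodesic}, a
shortest path from $0$ to $T+T'$ meets the line $\Re t=T$ at a bounded distance
from $T$. Cut the path there and join both pieces to $T$. This adds a bounded
width, and the original path has width $D_Q(0,T+T')$ by Lemma \ref{l.wkb}.

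(3) Suppose that $Q$ has simple zeros. The functions $e^{2\pi i\phi}Q$ all
define the same metric, so they have a common shortest path $\gamma$. Almost all
of them are generic. By Lemmas \ref{l.wkb} and \ref{l.geodesic},
$$
\int_0^1D_T(e^{2\pi i\phi}Q)\,d\phi
=\int_\gamma\int_0^1|\Re(e^{i\pi\phi}\sqrt Q\,dt)|\,d\phi
=\frac2\pi\len_Q\gamma\ge\frac2\pi c_0T .
$$
By (1), the lower bound holds for all $Q\in\CQ$. Put
$d_T(\theta)=D_T(Q_{\theta,0})$. In view of \eqref{rotation}, the mean of $d_T$
over $\T^2$ is at least $2c_0T/\pi$.

For $0\le t\le1$ we have $|d_T(\theta+t\omega)-d_T(\theta)|\le C$. So the mean
of $d_T$ over each circle $\theta_1=\mathrm{const}$ is at least $2c_0T/\pi-C$.
Fix $T_0$ for which this number exceeds $C_1+2$. By (2),
$$
d_{nT_0}(\theta)\ge\sum_{j<n}d_{T_0}(\theta_1,\theta_2+jT_0\alpha)-nC_1 .
$$
Since $T_0\alpha$ is irrational, the right side is at least $n$ for all large
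$n$, uniformly in $\theta$. Take $c_1=1/(2T_0)$.
\end{proof}

\subsection{From finite time to the Lyapunov exponent}

\begin{proof}[\textbf{Proof of Theorem C}]
Fix $T$ as in Lemma \ref{l.width}(3), with $c_1T\ge2C_1+2$. By continuity, there
is $\e\in(0,1)$ with $\sqrt\e<c_1/4$ such that
$$
D_T(Q_{\theta,\zeta})\ge\tfrac32c_1T\qquad
\text{for }|\Im\theta|\le\e,\ |\zeta|\le\e .
$$
By \eqref{ae} and Fubini's theorem, we can fix a real $\theta_1$ and a nonreal
$\zeta$ with $|\zeta|<\e$ such that $Q_x:=Q_{(\theta_1,x),\zeta}$ is generic for
almost every $x$ in the strip $|\Im x|<\e$.

Let $B_\hbar(x)$ be the transfer matrix of \eqref{semiclassical} from $0$ to
$T$, with $\theta=(\theta_1,x)$. The transfer matrix from $0$ to $2T$ is
$B_\hbar(x+T\alpha)B_\hbar(x)$. The functions
$$
\hbar\log\|B_\hbar(x)\|\qquad\text{and}\qquad
\hbar\log\|B_\hbar(x+T\alpha)B_\hbar(x)\|
$$
are periodic, locally Lipschitz, subharmonic and uniformly bounded in the strip.
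By Lemma \ref{l.wkb} they converge almost everywhere, and hence in
$L^1_{\rm loc}$, to the continuous functions $D_T(Q_x)$ and $D_{2T}(Q_x)$.

For subharmonic functions, convergence in $L^1_{\rm loc}$ implies convergence of
the gradients in $L^1_{\rm loc}$ \cite[Theorem 3.2.13]{hormander}. By Fubini's
theorem, there are a sequence $\hbar\to0$ and a circle $\Im x=y_1$ in the strip
on which both functions converge in $W^{1,1}$, and therefore uniformly. Put
$\mu=e^{c_1T/\hbar}$. By Lemma \ref{l.width}(2) and the choice of $T$, for small
$\hbar$ in the sequence and \emph{every} $x$ on this circle,
\begin{equation}\label{AP}
\|B_\hbar(x)\|\ge\mu,\qquad
\frac{\|B_\hbar(x+T\alpha)B_\hbar(x)\|}{\|B_\hbar(x+T\alpha)\|\,\|B_\hbar(x)\|}
\ge e^{-(C_1+1)/\hbar}\ge\mu^{-1/2}.
\end{equation}

Fix such an $x$, and let $B_j=B_\hbar(x+jT\alpha)$. Write
$B_j=\|B_j\|u_jv_j^*+R_j$, with unit vectors $u_j,v_j$ and
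$\|R_j\|=\|B_j\|^{-1}$. By \eqref{AP},
$|v_{j+1}^*u_j|\ge\mu^{-1/2}-3\mu^{-2}$. Suppose that a unit vector $w$
satisfies $|v_j^*w|\ge\frac14\mu^{-1/2}$. Then
$\|B_jw\|\ge\frac14\mu^{1/2}$, and the angle between $B_jw$ and $\C u_j$ is
$O(\mu^{-3/2})$. So $B_jw/\|B_jw\|$ satisfies the same condition with $j+1$ in
place of $j$. By induction,
\begin{equation}\label{lower}
\|B_{n-1}\cdots B_0\|\ge\bigl(\tfrac14\mu^{1/2}\bigr)^n,\qquad n\ge1 .
\end{equation}

It remains to return to the cocycle $A$. Put $t_0=\theta_1-i\tau\nu_1$ and
$x'=x-i\tau\nu_2-\alpha t_0$. Then
$$
\theta-i\tau\nu+t\omega=\bigl(t+t_0,\ x'+\alpha(t+t_0)\bigr).
$$
So the cocycle $B_\hbar(x)$ is conjugate to $A_T(x')$ at the nonreal energy
$E=\zeta\hbar^{-2}$. The conjugacy is the transfer matrix of \eqref{operator}
from $0$ to $t_0$, followed by $\operatorname{diag}(1,\hbar)$. It is periodic
and entire in $x'$. With $y=\Im x'$, the bound \eqref{lower} gives
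$$
L_\alpha(E,y)\ge\frac{c_1}{2\hbar}-\frac{\log4}T .
$$
On the other hand, Gronwall's inequality for the vector $(|E|^{1/2}\psi,\psi')$
gives
$$
L_\alpha(E,0)\le|E|^{1/2}+C\le\frac{c_1}{4\hbar}+C .
$$
For small $\hbar$, the first bound exceeds the second.
\end{proof}

\section{Proof of Main Theorem}\label{s.A}

\begin{proof}[\textbf{Proof of Theorem A}]
For an open interval $I$, let $F_I$ be the set of irrational $\alpha$ with
$I\subset\Sigma_{\alpha,\lambda}$. By \eqref{interior}, $L_\alpha=0$ on $I$ for
every $\alpha\in F_I$. If some $\alpha\in F_I$ were a limit of other points of
$F_I$, then Theorems B and C would contradict each other at $\alpha$. So every
point of $F_I$ is isolated, and $F_I$ is countable.

Let $\CE_\lambda$ be the union of $\Q$ and of the sets $F_I$, over all intervals
$I$ with rational endpoints. It is countable. For $\alpha\notin\CE_\lambda$, the
spectrum contains no interval, so it is a Cantor set.
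\end{proof}

Corollary \ref{c.mathieu} is the case
$V(\theta)=\lambda_1\cos2\pi\theta_1+\lambda_2\cos2\pi\theta_2$ with
$\lambda=1$.

\appendix

\section{Results at a fixed frequency}

\begin{proof}[\textbf{Proof of Corollary \ref{c.coupling}}]
Let $\CE$ be the union of the sets $\CE_\lambda$ over all nonzero rational
$\lambda$, and let $\alpha\notin\CE$. Suppose that $\Sigma_{\alpha,\lambda}$ has
interior points for uncountably many $\lambda$. Then there are an open interval
$I$ and couplings $\lambda_n\to\lambda$, with $\lambda_n\ne\lambda$, such that
$I$ lies in $\Sigma_{\alpha,\lambda}$ and in every $\Sigma_{\alpha,\lambda_n}$.

Fix $x$. Repeat the first paragraph of the proof of Lemma \ref{l.jets}, with the
coupling in place of the frequency. It shows that all the functions
$\partial_\lambda^bP/b!$ extend to $\Omega_I$. By Lemmas \ref{l.derivatives} and
\ref{l.max}, they are bounded by $C^{b+1}$ on a disc $U$ centred on $I$. For
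nonreal $E$, the function $P$ is real analytic in the coupling, again by Lemma
\ref{l.derivatives}. Summing the Taylor series, we conclude that $P$ extends
holomorphically to $U$ for every real coupling $\lambda'$ near $\lambda$.

At a real point of the resolvent set, the limits of $P$ from above and from
below are $\Pi_+(0)$ and $\Pi_-(0)$, which are different. Hence
$U\cap\R\subset\Sigma_{\alpha,\lambda'}$. Taking $\lambda'$ rational and
nonzero, we contradict $\alpha\notin\CE$.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{p.halfline}}]
Suppose that the spectrum contains an open half-line $I$. By \eqref{interior}
and Lemma \ref{l.kotani}, $P$ extends across $I$. Now
$\Pi_+(0)-\Pi_-(0)=\pm(2P-\mathrm{Id})$ for $\pm\Im E>0$, and the principal
branch of $\sqrt{-E}$ also changes sign across the positive axis. So for some
$R$, the function $\sqrt{-E}\,(\Pi_+(0)-\Pi_-(0))$ is holomorphic in $|E|>R$ and
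jointly continuous in $(x,E)$.

Conjugating by the transfer matrix extends $\Pi_+(t)-\Pi_-(t)$ to all $t\in\C$.
The upper right entry of this matrix is $-2g(t,x,E)$, where $g$ is the diagonal
Green function. Thus
$$
2\sqrt{-E}\,g(t,x,E)=\sum_{n\in\Z}g_n(t,x)E^{-n},\qquad|E|>R,
$$
with $g_n$ entire in $t$. For each $s\in\R$, Cauchy's estimate gives
\begin{equation}\label{laurent}
|g_n(t+is,x)|\le C_s(2R)^n,\qquad t\in[0,1],\ x\in\T .
\end{equation}

For real $t$, $g$ is a Herglotz function of $E$. By Lemma \ref{l.max}, the sum
of the series therefore grows at most polynomially. So the series coincides with
the asymptotic expansion as $E\to-\infty$, whose coefficients are the
Gelfand--Dickey polynomials \cite{GD}. With $q(t)=\lambda V(t,x+\alpha t)$, this
means that for $n\ge1$,
$$
g_n=4^{-n}\binom{2n}nq^n+
\bigl(\text{terms of degree less than $n$ in }q,q',q'',\dots\bigr).
$$
The identity extends to complex $t$.

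Let $\ell$ be a vertex of $\Delta$. The terms of lower degree do not contain the
harmonic $n\ell$. Extracting this harmonic in \eqref{laurent}, we obtain
$$
4^{-n}\binom{2n}n|\lambda\hat V_\ell|^n\,e^{-2\pi sn\,\ell\cdot\omega}
\le C_s(2R)^n .
$$
Letting $n\to\infty$ gives
$|\lambda\hat V_\ell|\,e^{-2\pi s\,\ell\cdot\omega}\le2R$ for all $s\in\R$. This
is impossible, because $\ell\cdot\omega\ne0$.
\end{proof}

\end{document}
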